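\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{utver}[theor]{Proposition}
\newtheorem{sledst}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{exa}[theor]{Example}
\newtheorem{observ}[theor]{Observation}
\newtheorem{rem}[theor]{Remark}
\newtheorem*{conven}{Convention}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}{\Large\sc Exponential sums in several variables and the irreducible components of their zero sets}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Ritt's theory factors an exponential sum $\sum p_\lambda e^{i\la\lambda,z\ra}$ into exponential sums. We ask how much further it factors into entire functions, that is, what the irreducible components of its zero set are.

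We answer this for real frequencies and any number $n\geqslant 2$ of variables. If the sum is irreducible in Ritt's sense and its frequencies are not collinear, then its zero set has exactly one component other than hyperplanes. No genericity or Diophantine condition is needed. This is a Bertini theorem for dense analytic subgroups of a torus, valid for every coset.

As applications, we describe the entire divisors of all such sums and the factorizations of finitely supported measures under convolution.
\end{abstract}

\section{Introduction and main results}

\subsection{Exponential sums.}
Take a finite set of frequencies $S\subset\R^n$ and the entire function
\begin{equation}\label{eq:sum}
F(z)=\sum_{\lambda\in S}p_\lambda e^{i\la\lambda,z\ra},\qquad z\in\C^n,\quad p_\lambda\in\C\setminus 0 .
\end{equation}
Such \emph{exponential sums} form a ring, whose units are the sums with one term. We call $F$ \emph{irreducible} if it is irreducible in this ring, and \emph{one-dimensional} if $S$ lies on a line. The algebraic side of factorization is classical, see \cite{R27} for $n=1$ and \cite{EP97} in general.

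\begin{observ}\label{ritt}
Every non-zero exponential sum is a finite product of one-dimensional sums and irreducible sums.
\end{observ}

The zero set of a one-dimensional sum is a union of parallel hyperplanes. The zero set of an irreducible sum is a transcendental hypersurface, and algebraic irreducibility gives no obvious control of its analytic components. For $n=1$ there are infinitely many of them. Let us call a component \emph{curved} if it is not an affine hyperplane.

\begin{theor}\label{thmain}
Let $F$ be an irreducible exponential sum which is not one-dimensional. Then the analytic set $\{F=0\}\subset\C^n$ has exactly one curved irreducible component, and $F$ vanishes on it with multiplicity one.
\end{theor}

\begin{exa}\label{exa}
1) The curve $1+e^{iz_1}+e^{iz_2}+e^{i(\sqrt2z_1+\sqrt3z_2)}=0$ is irreducible. It contains no lines by Observation \ref{hyper} below.

2) Hyperplanes do occur. The sum $(e^{iz_1}-1)+(e^{i\sqrt2z_1}-1)e^{iz_2}$ is irreducible, but is divisible by $z_1$ as an entire function.
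\end{exa}

\begin{rem}
1) Earlier work on the zeros of exponential sums describes an entire \emph{quotient} of two sums: see \cite{R29} for $n=1$, and \cite{BD74}, \cite{AG75} for $n>1$. There the divisor is assumed to be an exponential sum, while for us it is arbitrary. Analytic irreducibility is known for functions with three or more separated variables \cite{RST78}. The intersection theory of exponential varieties \cite{K24} is built without a notion of irreducibility, and \cite{RV17} studies a different, non-analytic notion for real zero sets. We know of no earlier description of the components of $\{F=0\}$ for arbitrary real frequencies.

2) The set $\{F=0\}$ is the intersection of an algebraic hypersurface in a torus with a dense analytic subgroup. For \emph{algebraic} subgroups, irreducibility statements of this kind are the toric Bertini theorems of \cite{Z10} and \cite{FMZ18}. For analytic subgroups of codimension one, the closest results are the Lefschetz theorems for the leaves of a single $1$-form \cite{S93}, \cite{Ro24}. Our subgroups have arbitrary codimension.
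\end{rem}

\subsection{Structure of the paper.}
The proof has three parts.

(1) A curved component occupies a positive proportion of the zero set (Proposition \ref{dense}). This is proved in Section 2 using almost periodicity.

(2) If the coefficients are twisted by a generic character, the zero set becomes irreducible (Theorem \ref{thgen}). The difficulty is that a connection between two sheets might escape to infinity as the twist varies. We exclude this in Section 3 by a length--area estimate, of the kind used in Gross's star theorem \cite{N70}.

(3) Far translates of $F$ approximate a generic twist. Together with (1), this gives the theorem for $F$ itself, at the end of Section 3.

The rest of the Introduction sets up the twists and derives the applications.

\subsection{Twists.}\label{ssetup}
Let $F$ be as in Theorem \ref{thmain}, and divide it by a unit so that $0\in S$. Choose a basis $\gamma_1,\ldots,\gamma_N$ of the group generated by $S$ and put $Az=(\la\gamma_1,z\ra,\ldots,\la\gamma_N,z\ra)$. Then $F(z)=\Phi(Az)$, where
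$$\Phi(\zeta)=P(e^{i\zeta_1},\ldots,e^{i\zeta_N}),\qquad P(w)=\sum_{m\in\mathcal A}p_mw^m,\qquad \mathcal A\subset\Z^N .$$
We use the irreducibility of $F$ only through the following consequence:
\begin{equation}\label{eq:irr}
P(w_1^k,\ldots,w_N^k)\ \mbox{ is an irreducible Laurent polynomial for every } k\geqslant 1 .
\end{equation}
Fix $\alpha,\mu\in\R^N$ such that the entries of $\mu$ are linearly independent over $\Q$, and the points $(\la m,\alpha\ra,\la m,\mu\ra)$, $m\in\mathcal A$, are not collinear. For a \emph{twist} $c\in\C^N$, define
$$F_c(a,t)=\Phi(c+a\alpha+t\mu),\qquad Z_c=\{F_c=0\}\subset\C^2,\qquad f_c(t)=F_c(0,t).$$
These depend on $c$ only modulo $2\pi\Z^N$. We identify a root $t$ of $f_c$ with the point $(0,t)\in Z_c$.

\begin{theor}\label{thgen}
For almost every $c\in\C^N$, the curve $Z_c$ is irreducible.
\end{theor}

\begin{theor}\label{thplane}
For every $c\in\C^N$, the curve $Z_c$ has exactly one curved component, and its multiplicity is one.
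\end{theor}

Theorem \ref{thmain} follows from the latter by taking plane sections.

\subsection{Application to entire divisors.}

\begin{observ}\label{hyper}
Assume that a sum \eqref{eq:sum} vanishes on a hyperplane $\la u,z\ra={\rm const}$. Distinct characters of the hyperplane are linearly independent, so no line parallel to $u$ meets $S$ in exactly one point. In particular, $u$ is proportional to a difference of two points of $S$. So the hyperplane components have real normals and come in finitely many directions.
\end{observ}

\begin{sledst}\label{divisors}
Let an entire function $G$ divide a non-zero exponential sum $F$. Then
$$G(z)=e^{h(z)}\,E(z)\prod_{j=1}^r\varphi_j(\la u_j,z\ra),$$
where $h$ is entire, $E$ is a factor of $F$ in the ring of exponential sums, $u_j\in\R^n$, and the $\varphi_j$ are meromorphic functions of one variable. If $\{F=0\}$ contains no hyperplanes, then $G=e^hE$.
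\end{sledst}

\begin{proof}
Factor $F$ as in Observation \ref{ritt}. By Theorem \ref{thmain}, the curved part of the divisor of $G$ equals that of a product $E$ of some of the factors. The divisor of $G/E$ then consists of hyperplanes contained in $\{F=0\}$. Apply the Weierstrass theorem in each of their directions.
\end{proof}

\begin{sledst}\label{conv}
Let $\nu$ be a non-zero finitely supported complex measure on $\R^n$, whose Fourier--Laplace transform $F$ vanishes on no hyperplane.

1) If $\nu=U*V$ with compactly supported distributions $U$ and $V$, then both are finitely supported measures.

2) Assume that $F$ is irreducible, and $U$ is a compactly supported distribution with $|\widehat U|=|F|$ on $\R^n$. Then $U$ equals $\nu$ or its conjugate reflection, up to a translation and a unimodular factor.
\end{sledst}

\begin{proof}
1) We have $\widehat U=e^hE$. An entire quotient of functions of exponential type has exponential type, so $h$ is affine. On $\R^n$, the function $\widehat U$ grows at most polynomially, and $|E|$ is bounded below on a relatively dense set. So $\re h$ is constant on $\R^n$, and $e^h$ is a unit of our ring.

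2) Put $G^*(z)=\overline{G(\bar z)}$. We have $\widehat U\widehat U^*=FF^*$, and the divisors of $F$ and $F^*$ are irreducible. So $\widehat U$ has the same divisor as $F$ or $F^*$, and we conclude as in 1).
\end{proof}

Part 2 extends Hayes's uniqueness theorem for phase retrieval \cite{H82}, in which both $\nu$ and $U$ are supported on a lattice.

Wilkie \cite{W23}, also crediting Zilber, raises the possibility that a manifold definable in $\C_{\exp}=(\C,+,\cdot,\exp)$ has a connected component which is not definable. This does not happen for our hypersurfaces.

\begin{sledst}
Every irreducible component of the zero set of an exponential sum is definable in $\C_{\exp}$ with parameters.
\end{sledst}

\begin{proof}
It suffices to treat the curved component of a sum $F$ as in Theorem \ref{thmain}. It consists of the points $z$ at which the order of $F$ exceeds the total multiplicity of the hyperplane components through $z$. This is a first order condition, because the orders are less than $|S|$, and the hyperplanes have finitely many directions.
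\end{proof}

\begin{rem}
The following questions are not settled here.

1) Is there a version of Theorem \ref{thmain} for complex frequencies or polynomial coefficients? Parts (1) and (3) of our proof rely on almost periodicity.

2) What are the components for a system of several equations?

3) Is the number of hyperplanes in Theorem \ref{thmain} finite? In a given direction they correspond to the common zeros of several univariate sums, so this is an instance of Shapiro's conjecture.
\end{rem}

\section{Roots and curved components}

We keep the notation of Subsection \ref{ssetup}.

\begin{conven}
The \emph{density} of a discrete set $T\subset\C$ is
$$\limsup_{R\to\infty}\#\{t\in T: |t|\leqslant R\}/R .$$
It is preserved by bijections that move points a bounded distance.

A subset of $\C^N$ is \emph{thin} if it is covered by countably many locally closed complex submanifolds of positive codimension. A thin set has measure zero in every translate of $\R^N$. For a holomorphic map from an analytic set of dimension at most $N+k$ to $\C^N$, the points with fibers of dimension greater than $k$ form a thin set. For $k=-1$, this says that the image is thin.
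\end{conven}

\subsection{Moving the roots.}

\begin{lemma}\label{circle}
There exist $\delta>0$ and $M$ with the following property. For all $c_0\in\C^N$ and $t_0\in\C$, there is $r\in(\frac12,1)$ such that, whenever $|c-c_0|\leqslant\delta$, the function $f_c$ has no roots on the circle $|t-t_0|=r$ and at most $M$ roots inside it.
\end{lemma}

\begin{proof}
Up to a constant factor, $f_{c_0}(t_0+t)=\sum_m y_me^{i\la m,\mu\ra t}$, where the vector $y$ lies on the unit sphere of $\C^{\mathcal A}$. The numbers $\la m,\mu\ra$ are distinct, so none of these functions vanishes identically. By compactness of the sphere, there are $\eta>0$ and $M$ such that each of them has modulus at least $\eta$ on some circle $|t|=r\in(\frac12,1)$, and has at most $M$ zeros inside. Passing from $c_0$ to $c$ multiplies each $y_m$ by $1+O(\delta)$, so Rouch\'e's theorem applies.
\end{proof}

Inside such a circle, the roots are those of a Weierstrass polynomial. The same holds for the roots lying on any given component of $Z_c$. Cutting a path into pieces of length $\delta$, we obtain the following.

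\begin{sledst}\label{move}
1) Along a path of twists of length $L$, a continuously varying root moves by at most $1+L/\delta$.

2) Every path in the $a$-plane lifts to every component of $Z_c$, with a prescribed starting point. In particular, every component contains a root of $f_c$.
\end{sledst}

We also recall two standard facts. The function $f_c$ has infinitely many roots, by Hadamard's theorem. If $\im c$ is bounded, then so are the imaginary parts of the roots, since otherwise an extreme term of $f_c$ dominates.

\begin{lemma}\label{persist}
Let $\sigma$ be a path from $(a_0,t_0)$ to $(a_1,t_1)$ in $Z_c$, along which the reduced curve is smooth and \'etale over the $a$-plane. Let $k$ be the multiplicity of $F_c$ along $\sigma$, and let $\varepsilon>0$ be small. If $c'$ is close enough to $c$ modulo $2\pi\Z^N$, then $F_{c'}(a_0,\cdot)$ has exactly $k$ zeros within distance $\varepsilon$ of $t_0$, counted with multiplicity. Every component of $Z_{c'}$ through one of them contains a point $(a_1,t)$ with $|t-t_1|<\varepsilon$.
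\end{lemma}

\begin{proof}
Surround every point of $\sigma$ by the circle of radius $\varepsilon$ in the $t$-direction. The function $F_c$ has no zeros on this compact tube, so neither does $F_{c'}$. Apply Rouch\'e's theorem and Corollary \ref{move}.2.
\end{proof}

\subsection{Multiple roots.}
Put $Q=\sum_m\la m,\mu\ra p_mw^m$, and let
$$W=\{\Phi=\partial_\mu\Phi=0\}\subset\C^N$$
be the preimage of $\{P=Q=0\}$. Thus $t$ is a multiple root of $f_c$ if and only if $c+t\mu\in W$. If $P$ divided $Q$, the quotient would be constant by comparison of Newton polytopes. This is impossible, so $\dim W\leqslant N-2$.

\begin{lemma}\label{connected}
The manifold $\mathcal U=\{(c,t): t\mbox{ is a simple root of }f_c\}$ is connected.
\end{lemma}

\begin{proof}
The map $(c,t)\mapsto(c+t\mu,t)$ identifies $\mathcal U$ with $(\{\Phi=0\}\setminus W)\times\C$. The first factor is the preimage of the smooth irreducible variety $X=\{P=0,\,Q\ne0\}$ in the universal cover of $(\C^\star)^N$. So we need the image $H$ of $H_1(X)$ in $H_1((\C^\star)^N)=\Z^N$ to be the whole lattice.

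By the connectivity criterion of \cite[Section 1]{EL18}, the preimage of $X$ under $w\mapsto(w_1^k,\ldots,w_N^k)$ is connected if and only if $H+k\Z^N=\Z^N$. By \eqref{eq:irr}, it is connected for every $k$. Hence $H=\Z^N$.
\end{proof}

\begin{lemma}\label{sparse}
For every $c_0$ and $\eta>0$, there are an open ball $U$ centered at $c_0$ and holomorphic functions $t_j:U\to\C$ with the following property. For every $c\in U$, the $t_j(c)$ are simple roots of $f_c$, and the remaining roots have density less than $\eta$.
\end{lemma}

\begin{proof}
In the compact torus $(c_0+\R^N)/2\pi\Z^N$, let $K_\varepsilon$ be the set of all $c$ such that $f_c$ has a root with $|\re t|\leqslant1$ and $|f_c'(t)|\leqslant\varepsilon$. These closed sets decrease to $K_0$, which lies in the thin set $W+\C\mu$. So the Haar measure of $K_\varepsilon$ tends to $0$ with $\varepsilon$.

Call a root $t$ of $f_{c_0}$ bad if $|f'_{c_0}(t)|\leqslant\varepsilon$. In this case $c_0+x\mu\in K_\varepsilon$ for all real $x$ with $|x-\re t|\leqslant1$. The line $c_0+\R\mu$ is equidistributed in the torus, and the number of roots with real part in a unit interval is bounded. So the density of the bad roots tends to $0$ with $\varepsilon$.

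The derivatives of $\Phi$ are bounded wherever $\im\zeta$ is bounded. By the implicit function theorem, all the other roots extend to simple holomorphic roots $t_j$ on a common ball $U$, which we take of radius less than $\delta$. Let $t$ be a root of $f_c$, $c\in U$, different from all $t_j(c)$. Continue it along the segment from $c$ to $c_0$. It never meets a simple root $t_j$, so it ends at a bad root, at distance less than $1$ from $t$. By Lemma \ref{circle}, the density of such $t$ is at most a constant times the density of the bad roots.
\end{proof}

\begin{lemma}\label{nolines}
For $c$ outside a thin set, $Z_c$ contains no lines.
\end{lemma}

\begin{proof}
Lines $a={\rm const}$ never lie in $Z_c$. Assume that the line $t+\kappa a=u$ does. Group the terms of $P$ according to the value of $\la m,\alpha-\kappa\mu\ra$, and let $P_1$ be one of the groups. Then $P$ and $P_1$ both vanish at $e^{i(c+u\mu)}$. In particular $P_1$ is not a monomial, which leaves finitely many values of $\kappa$, all real.

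The linear form $\la\cdot,\alpha-\kappa\mu\ra$ is constant on the Newton polytope of $P_1$, but not on that of $P$, by the choice of $\alpha$ and $\mu$. So $P$ does not divide $P_1$, and $c+u\mu$ lies in one of finitely many analytic sets of codimension at least two.
\end{proof}

\subsection{Curved components are relatively dense.}

\begin{utver}\label{dense}
For every $c$ and every curved component $Y$ of $Z_c$, there is $R$ such that every real number is within distance $R$ of a root of $f_c$ lying on $Y$. In particular, these roots have positive density.
\end{utver}

\begin{proof}
{\it I: far points.} Let $\Delta\subset\R^2$ be the convex hull of the frequencies of $F_c$. These have distinct second coordinates, so every edge of $\Delta$ is parallel to some vector $(\kappa,1)$. The corresponding inner normal ray is spanned by $\pm(1,-\kappa)$.

At a zero of $F_c$, no term can dominate all the others. So $\im(a,t)$ lies within a bounded distance of one of these rays. Hence there is $C$ such that, for large $h_0$, every point of $Z_c$ with $|\im a|>h_0$ satisfies $|\im(t+\kappa a)|\leqslant C$ for exactly one edge whose ray points to the relevant side. We call such a point \emph{far}, and call $\kappa$ its \emph{slope}. Far points with sufficiently close imaginary parts have the same slope.

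Near the ray, $F_c$ divided by one of the terms of the edge equals
$$g(t+\kappa a)+O(e^{-r_0|\im a|}),$$
where $g$ is a non-zero univariate exponential sum and $r_0>0$. As in Lemma \ref{circle}, every point $u$ with $|\im u|\leqslant C$ is the center of a circle of radius less than $1$ on which $|g|$ exceeds a fixed positive constant. Increasing $h_0$, we obtain the following.

\smallskip
$(*)$ Let $(a^*,t^*)$ be a far point of slope $\kappa$, and let $\Pi$ be the half-plane $\pm\im a>h_0$ containing $a^*$. There is a disc $D$ of radius less than $1$, centered at $t^*+\kappa a^*$, such that $Z_c\cap\{a\in\Pi,\ t+\kappa a\in D\}$ is a finite branched cover of $\Pi$.
\smallskip

We call this cover an \emph{end}. A component that meets an end has a point in it over every $a\in\Pi$.

{\it II: $Y$ has far points of two different slopes.} By Corollary \ref{move}.2, it has far points. Assume that they all have slope $\kappa$, and use the coordinates $u=t+\kappa a$ and $a$. Then $\im u$ is bounded on $Y$, since $\im t$ is bounded at the points which are not far.

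Let $G(u,a)$ be an entire function defining $Y$, and let $\rho(u)\leqslant\infty$ be the least modulus of a zero of $G(u,\cdot)$. By Hartogs's theorem, $-\log\rho$ is subharmonic outside the discrete set $\{u:G(u,0)=0\}$. It equals $-\infty$ for large $|\im u|$, and hence identically. So $u$ is constant on $Y$, and $Y$ is a line, which is a contradiction.

{\it III: repeating a connection.} Let $\kappa\ne\kappa'$ be slopes of far points of $Y$, and let $\mathcal C$ be an end of slope $\kappa$ meeting $Y$. Let $\mathcal D$ be the part of the divisor of $F_c$ formed by all the components that have a far point of slope $\kappa'$. It contains $Y$. Its part in $\mathcal C$ has a constant degree $d$ over the half-plane.

Choose $a_0$ in this half-plane so that the reduced curve $Z_c$ is \'etale over $a_0$. Let $z_1,\ldots,z_l$ be the points of $\mathcal D\cap\mathcal C$ over $a_0$. Their multiplicities add up to $d$. Join each $z_j$ to a far point $z_j'$ of slope $\kappa'$ by a path as in Lemma \ref{persist}.

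For real $x$, translation by $x(1,-\kappa)$ preserves $t+\kappa a$ and the imaginary parts of both coordinates. It changes the twist by $x(\alpha-\kappa\mu)$. By Bohr's theorem, this vector is as close to $2\pi\Z^N$ as we wish for all $x$ in a relatively dense set $\Xi\subset\R$.

For $x\in\Xi$, Lemma \ref{persist} gives $d$ zeros of $F_c$ in $\mathcal C$ over $a_0+x$, counted with multiplicity. Every component through one of them passes close to some $z_j'+x(1,-\kappa)$. So it has a far point of slope $\kappa'$ and belongs to $\mathcal D$. Thus these $d$ zeros exhaust $\mathcal D\cap\mathcal C$ over $a_0+x$, and one of them lies on $Y$. We conclude that, for every $x\in\Xi$, the curve $Y$ has a far point of slope $\kappa'$ at a bounded distance from $x(1,-\kappa)$.

{\it IV: conclusion.} Apply $(*)$ to this point. It shows that $Y$ passes at a bounded distance from $x(1,-\kappa)+y(1,-\kappa')$ for all $x\in\Xi$ and $y\in\R$. These points are relatively dense in $\R^2$. So $Y$ passes at a bounded distance from every point of $\{0\}\times\R$. It remains to move to the line $a=0$ by Corollary \ref{move}.
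\end{proof}

\section{Monodromy of components and the proof of Theorem \ref{thmain}}

\subsection{Tame segments.}
For $c,\beta\in\C^N$, consider the analytic set of \emph{branch points}
$$B=\{(a,t,\tau)\in\C^3:\ c+a\alpha+t\mu+\tau\beta\in W\},$$
and write $B_\tau\subset\C^2$ for its fibers.

\begin{defin}
The segment $[c,c+\beta]$ is \emph{tame} if two conditions hold.

(T1) Near every branch point with $\tau\in[0,1]$, the set $B$ is the graph of a holomorphic map $\tau\mapsto(b(\tau),\theta(\tau))$ with $b(\tau)\ne0$, and the multiplicity of $\theta(\tau)$ as a zero of $F_{c+\tau\beta}(b(\tau),\cdot)$ is constant. We call $v=|b'(\tau)|$ the \emph{speed} of the branch point.

(T2) The series $\sum_{j\geqslant1}4^j/E_j$ diverges, where
$$E_j=4^j+\int_0^1\sum_{q\in B_s,\ |q|\leqslant2^j}v(q)^2\,ds .$$
\end{defin}

Along a tame segment all roots of $f_{c+s\beta}$ are simple. So continuation defines a bijection between the roots of $f_c$ and those of $f_{c+\beta}$. It preserves density by Corollary \ref{move}.1.

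\begin{utver}\label{transport}
Two roots of $f_c$ lie on the same component of $Z_c$ if and only if their continuations along a tame segment $[c,c+\beta]$ lie on the same component of $Z_{c+\beta}$.
\end{utver}

\begin{proof}
Let $\mathcal M_s=Z_{c+s\beta}\setminus B_s$, and let $\mathcal M\subset\C^2\times[0,1]$ be the union of these sets. Since $B_s$ is discrete, the connected components of $\mathcal M_s$ correspond to the irreducible components of $Z_{c+s\beta}$. The roots form continuous sections of $\mathcal M\to[0,1]$. So it suffices to trivialize this map.

{\it I: a vector field.} Cover the part of $B$ over $[0,1]$ by a locally finite family of small open subsets of $\C^2\times[0,1]$. Choose them so that each meets $B$ in a single graph $(b_k,\theta_k)$, and stays within distance $1$ of this graph in each slice. Take subordinate smooth functions $\chi_k\geqslant0$ whose sum is at most $1$ everywhere and equals $1$ near $B$. Put $\omega=\sum_k\chi_kb_k'(s)$. Then:

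-- near a branch point, $\omega=b'(s)$ for the local branch $b$;

-- $|\omega(z,s)|$ is at most the largest speed of a point of $B_s$ within distance $1$ of $z$, and vanishes if there is no such point.

The projection $(a,t,s)\mapsto(a,s)$ is a local diffeomorphism on $\mathcal M$. So there is a unique vector field on $\mathcal M$ with $\dot s=1$ and $\dot a=\omega$. We show that its trajectories extend to all of $[0,1]$. The two directions of time are treated in the same way.

{\it II: trajectories have finite length.} Along a trajectory $z(s)=(a(s),t(s))$, put $L(s)=\int(1+|\omega|)\,ds$. By Corollary \ref{move}.1, there is $C$ such that $|z(s)|+1\leqslant CL(s)$ whenever $L(s)$ is large.

Assume that $L$ is unbounded. For large $j$, let $I_j$ be the time interval in which $CL$ grows from $2^{j-1}$ to $2^j$. During $I_j$, only the branch points with $|q|\leqslant2^j$ affect $\omega$. By the Cauchy--Schwarz inequality,
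$$(2^{j-1}/C)^2\leqslant|I_j|\int_{I_j}(1+|\omega|)^2\,ds\leqslant2|I_j|\,E_j .$$
Now (T2) gives $\sum|I_j|=\infty$, although the $I_j$ are non-overlapping subintervals of $[0,1]$.

{\it III: trajectories avoid $B$.} By II, $a(s)$ converges at the end of a maximal trajectory, and $t(s)$ is bounded. The limit set of $t(s)$ is connected and consists of roots, so $t(s)$ converges too.

Assume that the limit is a branch point. Near it, $a(s)-b(s)$ is constant along the trajectory, and hence is zero. Since the multiplicity in (T1) is constant, $\theta(s)$ is the only nearby zero over $a=b(s)$. So the trajectory lies in $B$, which is absurd. Thus the limit is in $\mathcal M$, and the trajectory extends to the end of $[0,1]$.
\end{proof}

\subsection{Preliminaries from o-minimal geometry.}
From now on, \emph{definable} refers to the real field with restricted analytic functions and all real powers. This structure is o-minimal and polynomially bounded \cite{M94}. We use the following standard facts, see \cite{DM96} and \cite{YC04}.

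(O1) The fibers of a definable family have a uniformly bounded number of connected components.

(O2) A bounded definable function on an open cell in $\R^2$ has a limit at all but finitely many boundary points.

(O3) If $g\geqslant0$ is a definable function on a compact box, and $g>0$ almost everywhere, then ${\rm vol}\{g<r\}\leqslant Cr^\varepsilon$ for some $C,\varepsilon>0$.

To see (O3), note that $g$ is continuous and positive outside a closed nowhere dense definable set. By polynomial boundedness, $g$ is bounded below by a constant times a power of the distance to this set. The $r$-neighborhood of this set has volume $O(r)$.

For $j,k\in\Z$, we call the set $\{|\re a-j|\leqslant1,\ |\re t-k|\leqslant1\}\subset\C^2$ the \emph{column} $(j,k)$. For bounded $c$ and $\tau$, the condition of being a branch point in the column $(0,0)$ is definable in terms of $c,\tau,\re a,\re t,e^{-\im a},e^{-\im t}$. The column $(j,k)$ for the twist $c$ is a translate of the column $(0,0)$ for the twist $c+j\alpha+k\mu$.

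\subsection{Almost all segments are tame.}

\begin{utver}\label{tame}
1) The segment $[c,c+\beta]$ is tame for almost all $(c,\beta)\in\C^N\times\C^N$.

2) For every $c_0$, the same holds for almost all $(c,\beta)\in(c_0+\R^N)\times i\R^N$.
\end{utver}

\begin{proof}
Fix $c_0$ and $\beta\ne0$. Put $c=c_0+x+i\sigma\beta$, where $(x,\sigma)$ is uniformly distributed in $(\R^N/2\pi\Z^N)\times[0,1]$. This distribution is invariant under real translations of $c$. We prove that $[c,c+\beta]$ is almost surely tame. Tameness is a Borel condition, so both statements follow by Fubini's theorem. In the second one, note that $i\sigma\beta$ is real.

Let $B^x$ be the set of branch points for the twist $c_0+x$. Our segment corresponds to the part of $B^x$ over $\tau\in[0,1]+i\sigma$.

{\it I: condition (T1).} Since $\dim W\leqslant N-2$, for $c_0+x$ outside a thin set we have $\dim B^x\leqslant1$, and $B^x\cap\{a=0\}$ is discrete. We consider only such $x$. The local conditions in (T1) then fail only over countably many values of $\tau$. So (T1) holds for all but countably many $\sigma$.

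{\it II: a column has finite height.} Let $H(c)\in[0,\infty]$ be the supremum of $|\im a|$ over the branch points of the segment in the column $(0,0)$, or $0$ if there are none. We claim that $H(c)<\infty$ almost surely.

Fix $x$, and consider the part of $B^x$ in this column over the unit square of values of $\tau$. Its fiber is infinite for a countable definable, and so finite, set of $\tau$. Over the rest of the square, a cell decomposition presents it as a finite union of continuous definable graphs. Those over open cells are holomorphic.

Assume that $|\im a|$ is unbounded near infinitely many points of the square. Then, for some open cell and some holomorphic branch $a=b(\tau)$ on it, $|\im b|$ is unbounded near every point of a boundary arc. By (O2), applied to $e^{-|\im b|}$, one of the functions $e^{\pm ib}$ tends to $0$ along a smaller arc. By Rad\'o's theorem it vanishes identically, which is absurd. So there are only finitely many such points, and our segment avoids them for all but finitely many $\sigma$.

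{\it III: heights grow logarithmically.} The function $e^{-H(c)}$ of $(x,\sigma)\in[0,2\pi]^N\times[0,1]$ is definable. By II and (O3), the probability that $H(c)>h$ is at most $Ce^{-\varepsilon h}$. The same holds for $H(c+j\alpha+k\mu)$, by invariance. By the Borel--Cantelli lemma, almost surely all these heights are finite, and
$$H(c+j\alpha+k\mu)\leqslant\tfrac3\varepsilon\log(|j|+|k|+2)$$
for all but finitely many $(j,k)$. Put $K=4/\varepsilon$. Then almost surely, for all large $j$, every branch point of the segment with $|q|\leqslant2^j$ satisfies $|\im a|\leqslant Kj$.

{\it IV: the area estimate.} Define $\widetilde E_j$ in the same way as $E_j$, but summing over the branch points with
$$|\re a|\leqslant2^j,\qquad|\re t|\leqslant2^j,\qquad|\im a|\leqslant Kj .$$
By III, almost surely $E_j\leqslant\widetilde E_j$ for large $j$.

Fix $x$. The integral of $\widetilde E_j-4^j$ over $\sigma$ is the integral of $\sum|b'(\tau)|^2$ over the unit square. This is the area, with multiplicity, of the projection of the corresponding part of $B^x$ to the $a$-plane. Components on which $a$ is constant contribute nothing. By (O1), the rest of one column covers almost every $a$ a bounded number of times, uniformly in $x$ and in the column. So each column contributes $O(j)$, and there are $O(4^j)$ columns. Thus the random variables $X_j=\widetilde E_j/(j4^j)$ have bounded expectations.

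{\it V: condition (T2).} By Fatou's lemma, almost surely
$$\liminf_{J\to\infty}\frac1{\log J}\sum_{j\leqslant J}\frac{X_j}j<\infty .$$
On the other hand,
$$\Big(\sum_{j\leqslant J}\frac1j\Big)^2\leqslant\sum_{j\leqslant J}\frac1{jX_j}\cdot\sum_{j\leqslant J}\frac{X_j}j .$$
So the series $\sum1/(jX_j)=\sum4^j/\widetilde E_j$ diverges almost surely, and (T2) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thgen}.}
By Lemma \ref{nolines} and Proposition \ref{tame}.1, almost every $c$ has two properties: $Z_c$ contains no lines, and $[c,c']$ is tame for almost every $c'$. Fix such a $c$. The roots of $f_c$ are simple. Let $Y$ be a component of $Z_c$, and let $T$ be the set of roots on it. By Proposition \ref{dense}, $T$ has density $\eta>0$.

Take $t_1\in T$ and any other root $t_2$. By Lemma \ref{connected}, the points $(c,t_1)$ and $(c,t_2)$ are joined by a path in $\mathcal U$. Its projection is a loop of twists, which we extend to a continuous map of a disc to $\C^N$. Cover the image by finitely many balls from Lemma \ref{sparse}, for this $\eta$.

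Triangulate the disc, with the base point as a vertex, and join the images of adjacent vertices by straight segments. If the triangulation is fine enough, then:

-- every triangle lies in one of the balls;

-- the boundary polygon lifts to a path in $\mathcal U$ from $(c,t_1)$ to $(c,t_2)$.

Both properties are stable. So we may perturb all the vertices except $c$ to make all the edges tame.

By Proposition \ref{transport}, continuation along any edge path takes $T$ to the set $T'$ of all roots on one component, and $T'$ has density $\eta$. Consider a triangle with a vertex at the end of this path. By Lemma \ref{sparse}, $T'$ contains a root that extends to a simple holomorphic root on a ball containing the triangle. Continuation around the triangle fixes this root and permutes the components. So it preserves $T'$.

The boundary polygon is a product of conjugates of the boundaries of triangles. So it preserves $T$, and $t_2\in T$. Thus all the roots of $f_c$ lie on $Y$, and $Z_c=Y$ by Corollary \ref{move}.2. \hfill$\square$

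\subsection{Proof of Theorem \ref{thplane}.}
Fix a twist $c_0$. The map $(c,\beta)\mapsto c+\beta$ identifies $(c_0+\R^N)\times i\R^N$ with $\C^N$. By Proposition \ref{tame}.2 and Theorem \ref{thgen}, there is a tame segment from some $c\in c_0+\R^N$ to a twist whose curve is irreducible. Then the roots of $f_c$ are simple, and $Z_c$ is irreducible by Proposition \ref{transport}. So any two roots of $f_c$ are joined by a path as in Lemma \ref{persist}, with $k=1$.

By Kronecker's theorem, there are real numbers $x_l$ such that $c_0+x_l\mu$ tends to $c$ modulo $2\pi\Z^N$. The curve $Z_{c_0+x_l\mu}$ is the translate of $Z_{c_0}$ by $(0,-x_l)$. Apply Hurwitz's theorem and Lemma \ref{persist} to the finitely many roots of $f_c$ in a disc. We obtain the following.

\smallskip
$(**)$ For every $R$ and all large $l$, the roots of $f_{c_0}$ in the disc $|t-x_l|\leqslant R$ are simple and lie on one component of $Z_{c_0}$.
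\smallskip

For large $R$ there are at least two such roots. Their component meets the line $a=0$ twice, so it is curved.

Now let $Y_1$ and $Y_2$ be any curved components of $Z_{c_0}$. By Proposition \ref{dense}, for some $R$ both contain a root in every disc $|t-x_l|\leqslant R$. A simple root lies on only one component, and this component has multiplicity one. So $(**)$ shows that $Y_1=Y_2$ and that its multiplicity is one. \hfill$\square$

\subsection{Proof of Theorem \ref{thmain}.}
The vectors $\gamma_j$ are independent over $\Q$. So, after a real linear change of coordinates, we may write $z=(z',t)\in\C^{n-1}\times\C$ and assume that $\mu=A(0,1)$ has $\Q$-independent entries. By Lemma \ref{circle}, every component of $\{F=0\}$ projects onto $\C^{n-1}$ with discrete fibers.

Since $S$ does not lie on a line, the vector $\alpha=A(\xi,0)$ satisfies the condition of Subsection \ref{ssetup} for all $\xi$ in a dense open subset of $\R^{n-1}$. The restriction of $F$ to the plane $z'=z_0'+a\xi$ is then $F_c$, with $c=A(z_0',0)$. Its zero set has a curved component by Theorem \ref{thplane}. So $\{F=0\}$ is not a union of hyperplanes.

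Let $Y_1$ and $Y_2$ be curved components of $\{F=0\}$. Near a general point of $Y_j$, the whole set $\{F=0\}$ is a graph $t=\varphi_j(z')$, and the Hessian of $\varphi_j$ is non-zero, since $Y_j$ is not a hyperplane. The exceptional points of $Y_j$ project to a set of measure zero. So we can choose general points $q_1\in Y_1$ and $q_2\in Y_2$ over the same $z_0'$. Then we choose $\xi$ as above so that neither Hessian vanishes on it.

The components of $Z_c$ through $q_1$ and $q_2$ are curved, and they lie in $Y_1$ and $Y_2$ respectively. By Theorem \ref{thplane}, they coincide and have multiplicity one. Hence $q_1\in Y_2$, so $Y_1=Y_2$, and $F$ vanishes on this component with multiplicity one. \hfill$\square$

\end{document}
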